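\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\usepackage[utf8]{inputenc}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}^\circ}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\git}{/\!\!/}
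\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Local structure of small contractions of O'Grady's tenfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the singularities of all small contractions of projective hyperk\"ahler manifolds of OG10 type: they are exactly the singularities of the Hamiltonian reductions of the minimal nilpotent orbit closure of $E_6$ by a maximal torus. The list has eight entries. The deepest one is not a Nakajima quiver variety, so the local description which formality provides for sheaves on K3 surfaces does not extend to all hyperk\"ahler manifolds. The main tool is the intermediate Jacobian fibration of a cubic fourfold.
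\end{abstract}

\maketitle

\section{Introduction}

A contraction of a projective hyperk\"ahler manifold $X$ is a birational morphism $X\to\ov X$ onto a normal projective variety. It is small if it contracts no divisor. Contractions govern the birational geometry of $X$, and their singularities are the local models for its flops and for its degenerations with finite monodromy.

Kaledin and Lehn \cite{KL07} described the singularities of O'Grady's moduli spaces of sheaves by means of a nilpotent orbit of $\mathfrak{sp}_4$. They also conjectured that $\RHom(F,F)$ is formal for a polystable sheaf $F$ on a K3 surface, and Budur and Zhang \cite{BZ19} proved this. The purpose of formality is that it makes every singularity of the moduli space a Nakajima quiver variety. One is led to ask:

\begin{question}\label{qu}
Which singularities occur on contractions of hyperk\"ahler manifolds? Are they always singularities of quiver varieties?
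\end{question}

We answer the first part for small contractions of OG10 type, and the second part negatively. Let $\OO$ be the minimal nilpotent orbit of $E_6$, let $T$ be a maximal torus of the adjoint group, and let $\mu:\ov\OO\to\ft$ be the projection to its Lie algebra. For $\lambda\in\ft$ put
$$ Z_\lambda=\mu^{-1}(\lambda)\git T .$$
This is a symplectic variety of dimension $22-2\cdot6=10$.

\begin{theorem}\label{thm:main}
Let $X\to\ov X$ be a small contraction of a projective hyperk\"ahler manifold of OG10 type. Then every germ of $\ov X$ is isomorphic to a germ of some $Z_\lambda$. Conversely, every germ of every $Z_\lambda$ occurs in this way.
\end{theorem}

\begin{theorem}\label{thm:quiver}
The germ of $Z_0$ at its vertex is not isomorphic to a germ of any Nakajima quiver variety.
\end{theorem}

There is no restriction on the relative Picard number in Theorem \ref{thm:main}. The singular germs of the $Z_\lambda$ are listed in Remark \ref{rmk:list}. Seven are hypertoric, and the eighth is the vertex of $Z_0$.

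Quiver varieties were known to give the local models for moduli of sheaves on K3 surfaces \cite{KL07,AS18,BZ19}, and more generally for moduli of objects in 2-Calabi--Yau categories \cite{Dav21}. Bakker and Lehn \cite{BL21} proved the same for contractions of K3$^{[n]}$ type of relative Picard number one, by deforming them to moduli spaces, and anticipated similar results for the O'Grady types. We follow their strategy, but deform to intermediate Jacobian fibrations \cite{DM96,LSV17,Sac23} instead. For a smooth cubic fourfold $Y$, let $\ov J_Y\to\PP^5$ be the model of this fibration on which the theta divisor $\Theta$ is relatively ample. The following statement takes the place of formality:

\begin{proposition}\label{prop:intro}
Assume that no hyperplane section of $Y$ is a cone over the Fermat cubic surface. Then every germ of $\ov J_Y\setminus\Theta$ is isomorphic to a germ of some $Z_\lambda$. Conversely, every germ of every $Z_\lambda$ occurs on $\ov J_Y\setminus\Theta$ for some smooth $Y$.
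\end{proposition}

Its proof combines Mumford's description of intermediate Jacobians as Prym varieties \cite{Mum74,Bea77} with the classical passage from line bundles on a spectral curve to Lax matrices \cite{AHH90,Bea90}. Theorem \ref{thm:main} then needs two more steps. We show that $\Theta$ hides no singularities, and we bound the relative Picard number by crossing walls.

The variety $Z_0$ is suggested by physics, where this torus quotient arises as a Coulomb branch attached to the cone over a cubic surface; see \cite{CSW21}. The last hypertoric entry in our list belongs to the matroid $R_{10}$, which Gwena \cite{Gwe05} found in the degeneration of intermediate Jacobians to the Segre cubic. For other Hamiltonian reductions of minimal orbits see \cite{FL26}.

By Theorem \ref{thm:main}, the singular locus of a small contraction of OG10 type has dimension at most $4$, and its local class groups have rank at most $6$. By Theorem \ref{thm:quiver} and \cite{Dav21}, some of these contractions are not even locally isomorphic to moduli spaces of semistable objects in a K3 category. We do not treat contractions with exceptional divisors, or the OG6 type.

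The ground field is $\CC$ and all germs are analytic. In \S\ref{sec:models} we study the local models and prove Theorem \ref{thm:quiver}. Proposition \ref{prop:intro} and Theorem \ref{thm:main} are proved in \S\ref{sec:OG}.

\section{Local Models via the Minimal Orbit of $E_6$}\label{sec:models}

\subsection{Generalities on the torus quotient}

We use the following facts on symplectic singularities from \cite{Kal06}. There are finitely many symplectic leaves. They are the strata obtained by repeatedly taking singular loci, so they do not depend on the symplectic form. The germ is constant along a leaf, and the normalization of a leaf closure has symplectic singularities. The fibres of a symplectic resolution are isotropic.

Let $\fg$ be the Lie algebra of type $E_6$. The cone $\ov\OO=\OO\cup\{0\}$ is normal, $\Pic\OO=0$, and the symplectic form $\omega$ of $\OO$ has weight $1$ under scaling. For $\xi\in\OO$, let $R$ be the set of roots in the lattice generated by the roots occurring in $\xi$. Let $\fg_R$ be the corresponding semisimple subalgebra.

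\begin{lemma}\label{lem:stab}
The root system $R$ is irreducible, and the stabilizer $T_\xi$ is a torus of dimension $6-\rk R$.
\end{lemma}

\begin{proof}
The element $\xi$ is nilpotent in $\ft+\fg_R$, so it lies in $\fg_R$. By the Jacobson--Morozov theorem, its component in each simple factor lies in the image of $(\ad\xi)^2$. This image is $\CC\xi$ because $\xi$ is minimal. Hence $R$ is irreducible. The irreducible subsystems of $E_6$ are $A_1,\dots,A_5,D_4,D_5,E_6$. Each is unique up to conjugacy and is spanned by part of a basis, so $T_\xi$ is connected.
\end{proof}

Put $W=\ov\OO\git T$. Let $\pi:\wt W\to W$ be the GIT quotient for a generic character of $T$, and let $\wt Z_\lambda\subset\wt W$ be the fibre over $\lambda\in\ft$.

\begin{proposition}\label{prop:res}
The variety $\wt W$ is smooth, $\pi$ is crepant, and $W$ has rational Gorenstein singularities. Each $Z_\lambda$ is normal and irreducible, and $\wt Z_\lambda\to Z_\lambda$ is a symplectic resolution. Moreover, every scheme-theoretic fibre $F$ of $\pi$ satisfies:
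\begin{itemize}
\item[(i)] some component of $F$ is generically reduced or has dimension $5$;
\item[(ii)] $b_2(F)\leq6$.
\end{itemize}
\end{proposition}

\begin{proof}
Semistable points have finite stabilizers, which are trivial by Lemma \ref{lem:stab}. So $\wt W\to\ft$ is smooth with symplectic fibres, and $K_{\wt W}$ is trivial. The general orbit is closed, so $\pi$ is birational. Grauert--Riemenschneider vanishing gives $\mathbf R\pi_*\cO=\cO$ and the first assertion.

It follows that $\mathbf R\pi_*\cO_{\wt Z_\lambda}$ is the Koszul complex of $\mu-\lambda$ on $W$. It lies in degrees $\geq0$ and in degrees $\leq0$. Hence $W\to\ft$ is flat and $\pi_*\cO_{\wt Z_\lambda}=\cO_{Z_\lambda}$. Thus $Z_\lambda$ is normal of dimension $10$ and is resolved by $\wt Z_\lambda$. It is irreducible because it degenerates to the normal cone $Z_0$.

Let $\xi\neq0$ have a closed orbit. Near $\xi$, the fixed locus of $T_\xi$ is the minimal orbit $\OO_R$ of $\fg_R$. Its normal space $M_R$ is a symplectic representation of $T_\xi$ without zero weights. Choose coordinates $z_i,w_i$ of opposite weights on it. By Luna's theorem, $F$ is the quotient by $T_\xi$ of the semistable part of the null cone of $M_R$. A component of the null cone is given by the vanishing of one of $z_i,w_i$ for each $i$. It is generically reduced because each $z_iw_i$ is invariant. This proves (i) away from the vertex, with $\dim F=\frac12\dim M_R-\dim T_\xi$. For $R=A_1$ this number is $5$. So the fibre over the vertex has dimension $5$, by semicontinuity and isotropy.

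By scaling, $F$ is homotopy equivalent to $M_R^{ss}/T_\xi$, or to $\wt W$ in the case of the vertex. These are equivariant resolutions of cones with rational singularities, so their $H^2$ is their Picard group. The latter is generated by the characters of the torus, which gives (ii).
\end{proof}

\begin{remark}\label{rmk:list}
By the equivariant Darboux theorem, the germ of $Z_\lambda$ at a closed orbit of type $R$ is the product of $\CC^d$ and the Hamiltonian reduction of $M_R$ by $T_\xi$. Here $d=\dim\OO_R-2\rk R$ is the dimension of the leaf. The type $E_6$ gives smooth points, and the other types are as follows:
$$
\begin{array}{c|cccccccc}
R&D_5&D_4&A_5&A_4&A_3&A_2&A_1&\text{vertex}\\ \hline
\dim M_R&8&12&12&14&16&18&20&\\
\dim T_\xi&1&2&1&2&3&4&5&6\\
d&4&2&0&0&0&0&0&0
\end{array}
$$
\end{remark}

We also need a description of $W$ by matrices. Inside $\so_{10}\times\CC$, the locus $\{(x,m)\mid x^2=m^2,\ m\neq0\}$ has two components. They are distinguished by the family of the maximal isotropic subspace $\ker(x-m)$. Let $\cN$ be the closure of either one, and let $T'\subset SO_{10}$ be the diagonal torus.

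\begin{lemma}\label{lem:spinor}
The variety $W$ is the normalization of $\cN\git T'$, compatibly with scaling.
\end{lemma}

\begin{proof}
We use a well-known chart of $\OO$; cf.\ \cite{LSS88}. Write $\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$ with $\fg_0=\so_{10}\oplus\CC$. Then $S=\OO\cap\fg_1$ is the $11$-dimensional variety of nonzero pure spinors. The centralizer of $s\in S$ in $\fg_{-1}=\fg_1^*$ is the annihilator of the tangent space $[\fg_0,s]$. So $(s,a)\mapsto\exp(\ad a)s$ identifies $T^*S$ with an open subset of $\OO$. Its complement contains no divisor, because $\Pic\OO=0$ and $T^*S$ has only constant units. Hence $\CC[\ov\OO]=\CC[T^*S]$.

The quotient of $T^*S$ by the central $\CC^*$ of the Levi subgroup parametrizes triples $(I,x,m)$. Here $I\subset\CC^{10}$ is maximal isotropic of the given family, and $x\in\so_{10}$ acts on $I$ by the scalar $m$. This smooth variety is projective and birational over $\cN$, and isomorphic to it where $m\neq0$. It remains to take $T'$-invariants.
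\end{proof}

\subsection{Comparison with quiver varieties}

For a quiver $Q$ and a dimension vector $\alpha$, let $M(\alpha)$ be the variety of semisimple modules over the preprojective algebra. Every germ of a quiver variety is the germ of some $M(\alpha)$ at the origin. The variety $M(\alpha)$ has symplectic singularities, and its leaves are given by the representation types \cite{BS21}.

If the distinct simple summands of a module have dimension vectors $\beta_i$, its leaf has dimension $2\sum p(\beta_i)$, where $1-p$ is the Tits form. Simple modules with $p=0$ are supported at a vertex. Those with $p=1$ have the minimal imaginary root $\delta$ of a full affine subquiver as dimension vector, and then $M(\delta)$ is the corresponding Kleinian singularity \cite{CB01}.

\medskip
\noindent{\bf Proof of Theorem \ref{thm:quiver}.}
By Remark \ref{rmk:list}, the leaves of $Z_0$ have dimension $0$, $2$, $4$ or $10$. Since $Z_0$ is a cone, its vertex is the only leaf of dimension $0$. For each of the $45$ subsystems $R$ of type $D_4$, the torus reduction of $\ov\OO_R$ is the Kleinian singularity $D_4$. Indeed, $\ov\OO_R$ is the reduction of $\CC^2\otimes\CC^8$ by $SL_2$, so we obtain $M(\delta)$ for $\wt D_4$. Thus $Z_0$ has $45$ leaves of dimension $2$. They are its only minimal nonzero leaves, because $D_4\subset D_5$.

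Suppose that $(Z_0,0)\cong(M(\alpha),0)$. We may assume that all $\alpha_i>0$. The quiver has no loops, since the origin is a leaf. If it had a cycle, let $\beta$ be the sum of the vertices of a shortest one. Then $M(\beta)$ is a Kleinian singularity of type $A$ or a minimal orbit closure of type $A$. It is the normalized closure of a minimal nonzero leaf, which is impossible. So $Q$ is a forest. Similarly, every full affine subquiver with $\delta\leq\alpha$ has type $\wt D_4$.

Call a vertex $i$ a centre if $\alpha_i\geq2$ and $i$ has at least four neighbours. Two centres cannot be adjacent, as they would give a subquiver $\wt D_5$ with $\delta\leq\alpha$. Now we use that there is no leaf of dimension $6$.
\begin{itemize}
\item A centre has at most five neighbours, since the star $(2;1^6)$ carries a simple module with $p=3$.
\item We never have $3\delta\leq\alpha$.
\item There are at most two centres. Otherwise, choose a subquiver $\wt D_4$ at each of three centres and a simple module of dimension $\delta$ on each. Identify the one-dimensional spaces at shared outer vertices. Each connected piece is a simple module, and its $p$ is the number of stars in it. The sum is $3$.
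\end{itemize}
A leaf of dimension $2$ is determined by $\delta$ and by the multiplicity of the corresponding summand. So there are at most $2\cdot5\cdot2<45$ of them, a contradiction. \qed

\subsection{Cubic threefolds}\label{sec:lax}

Let $\fh\subset\CC^5$ be the set where $h_1^2,\dots,h_5^2$ are distinct. We identify $h\in\fh$ with $\mathrm{diag}(h,-h)\in\so_{10}$. Consider cubic forms in $p,q,t,u,w$ of the shape
\begin{equation}\label{eqn:normal}
f=tq^2+2mw\,pq-up^2+2a(t,w)\,p+2b(u,w)\,q+c(t,u,w).
\end{equation}
Projection from the line $t=u=w=0$ is a conic bundle. Its discriminant is the quintic
$$ D=-(tu+m^2w^2)c-ta^2+ub^2+2mw\,ab .$$
Let $V$ be the variety of pairs $(h,f)$ such that
$$ a(t,0)=h_1\cdots h_5\,t^2,\qquad b(u,0)=u^2,\qquad D(t,u,0)=\prod(u-h_i^2t). $$
The surface $f=w=0$ is smooth and is determined by $h$. So $V=\fh\times\CC^{11}$, where we give weight $k$ to the coefficients of monomials of degree $k$ in $w$. Six coordinates have weight $1$. The other five correspond to adding $lw^2$ to $f$, for a linear form $l$. Let $V^\circ\subset V$ be the locus where the quintic is smooth. Over $V^\circ$ the threefold is smooth as well.

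\begin{lemma}\label{lem:normal}
Let $P\subset GL_5$ be the stabilizer of the linear form $w$.
\begin{itemize}
\item[(i)] If a cubic form cuts out a smooth surface on $w=0$, other than the Fermat surface, then it is $P$-equivalent to a form in $V$.
\item[(ii)] The map from $P\times V$ to the space of cubic forms is smooth.
\item[(iii)] For any $(h,f)\in V$ and general $l$, we have $(h,f+lw^2)\in V^\circ$.
\end{itemize}
\end{lemma}

\begin{proof}
A line on a smooth cubic surface contains at most two Eckardt points, and only the Fermat surface has $18$ of them \cite[Chapter 9]{Dol12}. So some line contains at most one. Move it to $t=u=w=0$.

The residual conics cut out a base point free pencil on this line, which we can write as $\langle p^2,q^2\rangle$. Taking the coefficients of $q^2$ and $-p^2$ as $t$ and $u$, and completing squares, we reach \eqref{eqn:normal}. The vanishing of $a(t,0)$ or of $b(u,0)$ means that the corresponding point $pq=0$ of the line is an Eckardt point. After exchanging $p$ and $q$ if necessary and rescaling, we get $b(u,0)=u^2$. The roots of $D(t,u,0)$ then give $h$, which proves (i). Each step can be performed holomorphically on small deformations of a form in $V$, which proves (ii).

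By scaling, it suffices to prove (iii) when the coordinates of weight $1$ vanish. The quintic is smooth along $w=0$. Vary the coefficient of $w^3$ in $c$. Bertini's theorem confines the singular points to $tu=0$. At a point with $t=0\neq u$ we have $b=0$, and $\partial_tD=-uc-a^2$ is nonzero for a general choice. The case $u=0\neq t$ is symmetric. At $t=u=0$ the gradient is $(-a^2,b^2)$, which is nonzero for general $l$.
\end{proof}

Let $\cJ\to V^\circ$ be the family of intermediate Jacobians. Let $\Theta\subset\cJ$ be the theta divisor, normalized so that its unique singular point in each fibre is the origin \cite{Bea82}.

\begin{proposition}\label{prop:lax}
There are a $\CC^*$-equivariant morphism $\Psi:W\times\fh\to V$ over $\fh$, and an open immersion $\Phi:\cJ\setminus\Theta\to W\times\fh$ over $V$. The preimages under $\Psi$ of the affine spaces $\{(h,f+lw^2)\}_l$ are the varieties $Z_\lambda\times\{h\}$.
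\end{proposition}

\begin{proof}
Let $C$ be the quintic at a point of $V^\circ$. Let $\wt C\to C$ be the connected \'etale double cover parametrizing the lines in the singular conics, with involution $j$. Each such line meets $t=u=w=0$ in a point $(p:q)$. The formula $y=tq/p+mw$ defines an anti-invariant section of $\cO_{\wt C}(1)$ with
\begin{equation}\label{eqn:y}
y^2=tu+m^2w^2 .
\end{equation}
By \cite{Mum74,Bea77}, the fibre of $\cJ\setminus\Theta$ parametrizes the line bundles $\cL$ on $\wt C$ with $\Nm\cL\cong K_C$ and $H^0(\cL)=0$.

The map $\rho=(t:w):\wt C\to\PP^1$ has degree $10$. Since $\cL$ has no cohomology, $\rho_*\cL=E\otimes\cO(-1)$ with $\dim E=10$. The isomorphism $\cL\otimes j^*\cL\cong K_{\wt C}$ and the trace give a nondegenerate symmetric form on $E$, unique up to a scalar. Multiplication by $y$ is skew for this form.

Over $w=0$ there are ten distinct points, where $y/t=\pm h_i$. Their labelling extends over the locus $h_i=0$ of $V^\circ$, because they form an \'etale cover of $V^\circ$. They determine an isometry $E\cong\CC^{10}$ up to $T'$, under which $y$ acts as $th+wx$ with $x\in\so_{10}$. Setting $t=0$ in \eqref{eqn:y} gives $x^2=m^2$. Moreover
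\begin{equation}\label{eqn:char}
\det(y-th-x)=t^5D\bigl(t,(y^2-m^2)/t,1\bigr).
\end{equation}
Since $\cJ$ is irreducible, we obtain a morphism $\cJ\setminus\Theta\to(\cN\git T')\times\fh$ for one of the two choices of $\cN$. Both sides have dimension $21$.

We claim that it is quasi-finite and birational. First, the map $(h,f)\mapsto(h,m,D)$ is finite. Indeed, it is graded, and if $m=0$ and $D$ does not involve $w$, then neither do $a,b,c$, as one sees by setting $u=0$ or $t=0$. This map is also generically injective. For $w=1$ we have
$$ tD=(tu+m^2)(b^2-tc)-(ta-mb)^2 ,$$
so for $m\neq0$ the substitution $u=-m^2/t$ recovers $a$ and $b$, and hence $c$.

Next, fix $(h,f)$. The functions $t/w$ and $y/w$ generate the function field of $\wt C$, so \eqref{eqn:char} is irreducible. Hence $h$ and $x$ have no common nontrivial invariant subspace, and the $T'$-orbit of $x$ is closed. This orbit determines $\rho_*\cL$ with the action of $y$, and therefore $\cL$. The claim follows.

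By Lemma \ref{lem:spinor} and Zariski's main theorem, the morphism lifts to an open immersion $\Phi$ into $W\times\fh$. The coordinates of $V$ are integral over the ring generated by $\cO(\fh)$, $m$ and the coefficients of \eqref{eqn:char}. So they are regular on $W\times\fh$, which defines $\Psi$. For fixed $h$, the six coordinates of weight $1$ pull back to $T$-invariant linear forms on $\fg$, that is, to components of $\mu$. They are independent, because $\Psi$ is dominant over $h$ by Lemma \ref{lem:normal} (iii). This gives the last assertion.
\end{proof}

\subsection{Preservation of singularities}

The following variant of Moser's argument will carry singularities from the $Z_\lambda$ to compact varieties. It is a local counterpart of the description of locally trivial deformations in \cite{BL21}.

\begin{lemma}\label{lem:moser}
Let $\pi:\wt\cW\to\cW$ be a projective morphism of flat families over a disc $\Delta$. Assume that $\wt\cW$ is smooth over $\Delta$ with a relative symplectic form $\sigma$, and that each $\pi_s$ is a resolution of a normal space of dimension $2n$. Let $x_s$ be a section of $\cW$ whose scheme-theoretic preimage is $F\times\Delta$. If some component of $F$ is generically reduced or has dimension $n$, then $(\cW_s,x_s)\cong(\cW_0,x_0)$ for small $s$.
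\end{lemma}

\begin{proof}
We work on the germ of $\wt\cW$ along $F\times\{0\}$, and let $A\subset\cO$ be the sheaf of functions of $s$ alone. The canonical bundle is trivial, so $H^i(\cO)=0$ for $i>0$. Locally, $\partial_s$ has lifts preserving $\sigma$, and they form a torsor under the sheaf $\cO/A$ of Hamiltonian vector fields. The class of this torsor in
$$ H^1(\cO/A)=H^2(A)=H^2(F,\CC)\otimes\cO_{\Delta,0} $$
is, up to sign, the Gauss--Manin derivative of $[\sigma]$.

Now $H_2(F,\QQ)$ is spanned by curves \cite[\S12.1]{KM92}, and $\sigma$ pulls back to zero on $C\times\Delta$ for every smooth curve $C\to F$. So $[\sigma]=0$, and a global lift exists. It descends to $\cW$, and its flow trivializes the family near $x_0$. Thus $x_s$ corresponds to a point of $\cW_0$ near $x_0$. This point lies on the leaf of $x_0$ provided that the two leaves have the same dimension.

Let $y$ be a general point of the given component of $F$, let $e$ be its dimension, and let $K$ be the kernel of $d\pi_s$ at $y$. The Hamiltonian vectors of functions on $\cW_s$ span $K^\perp$ at $y$. So the leaf of $x_s$ has tangent space $K^\perp/(K\cap K^\perp)$. If the component is generically reduced, then $K$ is its tangent space, which is isotropic. If $e=n$, then $K$ contains a Lagrangian subspace. In both cases the leaf has dimension $2n-2e$, independently of $s$.
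\end{proof}

\section{Local Structure on O'Grady's Tenfolds}\label{sec:OG}

\subsection{Local structure for intermediate Jacobian fibrations}

Let $Y$ be a smooth cubic fourfold. The intermediate Jacobians of its smooth hyperplane sections carry the Donagi--Markman symplectic form $\sigma$. In a chart of hyperplanes $z=l$, where the sections have equations $f_l$, this form is described as follows; see \cite{DM96} and \cite[\S1]{LSV17}. It vanishes on the fibres and on the zero section, and it induces the Griffiths isomorphism
\begin{equation}\label{eqn:DM}
\dot l\longmapsto\Res\frac{\dot l\,\Omega}{f_l^2}
\end{equation}
from the tangent space of the base to the $1$-forms on the fibre. Let $\gamma$ be the wedge product of these five $1$-forms. It depends only on the cubic form $f_l$, and $\sigma^5$ is a constant multiple of $\gamma\wedge dl$.

\begin{theorem}[{\cite{LSV17}, \cite[Theorem 1 and \S1]{Sac23}}]\label{thm:sacca}
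This family extends to a flat Lagrangian fibration over $\PP^5$, whose total space is a projective hyperk\"ahler manifold of OG10 type. The fibres are irreducible outside codimension $2$ in $\PP^5$.
\end{theorem}

By \cite{BCHM10}, a sequence of flops over $\PP^5$ leads to a model $J$ on which $\Theta$ is relatively semiample. It is again smooth \cite{GLR13}. Let $J\to\ov J=\ov J_Y$ be the contraction to the relative ample model of $\Theta$. It is small, because every vertical prime divisor of $J$ is the full preimage of a divisor of $\PP^5$. By the base point free theorem, $\Theta$ is Cartier on $\ov J$.

\medskip
\noindent{\bf Proof of Proposition \ref{prop:intro}.}
Fix $v=(h,f)\in V$ and a quadratic form $G$ in $p,q,t,u,w,z$. Consider the pencil of cubic fourfolds
$$ Y_s:\quad f+z\bigl((1-s)w^2+sG\bigr)=0 .$$
We assume that its general member is smooth. This holds for general $G$, because $f$ has isolated singularities. The sections $z=l$ form a family of cubic forms $f_{l,s}$ over $\CC^5\times\CC$. Over the closed set $\{l=0\}\cup\{s=0\}$ we have $f_{l,s}=f+lw^2$.

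By Lemma \ref{lem:normal} (ii), the map $(l,s)\mapsto(h,f+lw^2)$ on this closed set extends to a morphism $\cB\to V$ on a connected \'etale neighbourhood, which classifies the family $f_{l,s}$ up to $P$. Let
$$ \wt\cW\longrightarrow\cW\longrightarrow\cB $$
be the pullback of $\wt W\times\fh\to W\times\fh\to V$. Write $\cB_s$ for the component through $l=0$ of the slice at $s$, and $\wt\cW_s$, $\cW_s$ for the parts over it. The fibres over $l=0$ do not depend on $s$. By Proposition \ref{prop:lax}, $\wt\cW_0\to\cW_0$ is $\wt Z_\lambda\to Z_\lambda$ for some $\lambda$.

Call $s$ \emph{admissible} if $Y_s$ is smooth and the general point of $\cB_s$ maps to $V^\circ$. By Lemma \ref{lem:normal} (iii), all but finitely many $s$ are admissible. The crepant map $\pi$ is an isomorphism over the image of $\Phi$. So \eqref{eqn:DM} defines a relative symplectic form $\sigma$ on an open subset of $\wt\cW$, which meets $\wt\cW_0$ in a dense subset.

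\smallskip
\emph{Step 1: the form $\gamma$ generates the relative canonical sheaf of $\wt W\times\fh$ over $V$.}
The space $\wt\cW$ is locally cut out by $16$ equations in a smooth variety of dimension $27$, and $\wt\cW_0$ is smooth of dimension $10$. Hence $\wt\cW$ is smooth over the $s$-line along $\wt\cW_0$. For admissible $s$, the form $\sigma$ is regular on every smooth birational model, by Theorem \ref{thm:sacca}. So no polar divisor of $\sigma$ meets $\wt\cW_0$.

Let $v$ vary with $h$ fixed. The forms $\sigma|_{s=0}$ make up a rational relative form on $\wt W\to\ft$, which is regular on each fibre. Its locus of definition meets every fibre, so it has no polar divisor. It has weight $1$, because the numerator and denominator in \eqref{eqn:DM} have weights $3+4$ and $6$. Thus $\sigma^5/\omega^5$ is a nonzero regular function of weight $0$ on $\wt W$, that is, a constant. This proves Step 1. Since $\pi$ is crepant, the same statement holds for $W\times\fh$.

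\smallskip
\emph{Step 2: $\wt W\times\fh$ and $W\times\fh$ are faithfully flat over $V$, and both equal $\cJ\setminus\Theta$ over $V^\circ$.}
Take a point of the fibre over $v$. For small general $s$, the space $\wt\cW_s$ is smooth and symplectic near this point. It is birational over $\cB_s$ to the pullback of the fibration $J$ attached to $Y_s$. All fibres of $J\to\PP^5$ are isotropic \cite{Mat00}. Passing to a common resolution, we see that the fibre over $v$ is isotropic near our point. So it has dimension at most $5$, and both morphisms are flat. Their image is open, is stable under scaling and contains $\fh\times\{0\}$, so it is $V$.

Over $V^\circ$, the birational map from $\wt W\times\fh$ to the abelian scheme $\cJ$ is a morphism. It is \'etale by Step 1, hence an open immersion. If its image met $\Theta$, the generic fibre would have only constant functions. This is impossible, because its functions separate the points of the image of $\Phi$.

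\smallskip
\emph{Step 3: for admissible $s$, the space $\cW_s$ is the pullback of $\ov J_{Y_s}\setminus\Theta$ to $\cB_s$, and $\wt\cW_s$ is smooth.}
By Steps 1 and 2, $\cW_s$ and $\wt\cW_s$ are integral and Gorenstein, and $\sigma^5$ generates their dualizing sheaves. As $\sigma$ is regular on a resolution, their conductors are trivial. So they are normal, with symplectic singularities.

The form $\sigma^5$ vanishes along every divisor that is exceptional over $J$. Therefore every prime divisor of $\cW_s$ is a divisor on the pullback of $J$. Conversely, over each prime divisor of $\cB_s$ there is at least one prime divisor of $\cW_s$, and exactly one of $J$. Thus $\cW_s$ and the pullback of $\ov J\setminus\Theta$ are isomorphic in codimension $1$. Both are normal and affine over $\cB_s$, so they are isomorphic.

Since $J\to\ov J$ is small, $\cW_s$ is terminal, and so is its crepant model $\wt\cW_s$. The singular locus of $\wt\cW_s$ therefore has codimension at least $4$ \cite{Nam01}. But $\wt\cW_s$ is a local complete intersection, and a symplectic singularity of this kind is singular in codimension at most $3$ \cite[Proposition 1.4]{Bea00}. Hence $\wt\cW_s$ is smooth.

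\smallskip
\emph{Step 4: conclusion.}
Let $(\xi,h)\in\Psi^{-1}(v)$. It defines a section $x_s$ of $\cW$ over $l=0$, whose preimage is the constant family $\pi^{-1}(\xi)$. As in Step 1, $\sigma$ is regular and symplectic along $\wt\cW_s$ when $s$ is zero or admissible. By Proposition \ref{prop:res} (i), Lemma \ref{lem:moser} applies at each such $s$. These values form a connected set, so
$$ (\cW_s,x_s)\cong(Z_\lambda,\xi)\qquad\text{for every admissible }s. $$
We can start from any $\xi$ by taking $v=\Psi(\xi,h)$. With Step 3, this proves the second assertion.

For the first assertion, we must write a given $Y$ and a given hyperplane section as an admissible $Y_1$ and $\{z=0\}$. The section has isolated singularities, so its equation is $f=f_3+wf_2+w^2f_1+w^3f_0$ with $f_3$ smooth.

We claim that its smooth hyperplane sections are all isomorphic only if it is a cone. Indeed, put $w=\varepsilon l$. The lowest term in $\varepsilon$ must lie in the Jacobian ideal of $f_3$ for every $l$. By Macaulay's duality, $f_2$ lies in this ideal, and it can be removed by a translation. Then $f_1=0$ and $f_0=0$ for the same reason.

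So for a general linear form $w$ on $\PP^5$, the surface $f=w=0$ is smooth and is not the Fermat surface. By Lemma \ref{lem:normal} (i) we can write $Y=Y_1$. Consider the pairs consisting of a line in $Y\cap\{w=0\}$ and a hyperplane containing it. They form an irreducible variety, dominated by $\cB_1$. As $w$ is general, a general pair gives a general line on a general hyperplane section. Its quintic is smooth, so $s=1$ is admissible. \qed

\subsection{Local structure for arbitrary small contractions}

Let $X$ be of OG10 type, and let $\Lambda=H^2(X,\ZZ)$ with its Beauville--Bogomolov form $q$. It has signature $(3,21)$ and discriminant $3$. We identify $H_2(X,\ZZ)$, modulo torsion, with $\Lambda^\vee$. We use the following results.
\begin{itemize}
\item[(a)] Every isometry between such lattices is, up to sign, a parallel transport operator \cite{Ono22}.
\item[(b)] The nef cones of the hyperk\"ahler birational models of $X$ are chambers for the walls $\beta^\perp$, where $\beta\in\Lambda^\vee$ is algebraic and $-4\leq q(\beta)<0$. The classes with $q(\beta)=-2$ or $-2/3$ give the divisorial walls, and each has an effective nonzero multiple \cite{MO22}.
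\item[(c)] Let $\eta$ be the pullback to $J$ of the hyperplane class of $\PP^5$. Then $q(\eta)=0$, $q(\eta,\Theta)=1$ and $q(\Theta)=-2$. The orthogonal complement of $U=\langle\eta,\Theta\rangle$ is Hodge isometric to $H^4(Y,\ZZ)_{\mathrm{prim}}(-1)$ \cite{Sac23,Ono22,DMS24}.
\item[(d)] A period comes from a smooth cubic fourfold if and only if the dual of this complement has no algebraic class of square $-2$ or $-2/3$ \cite{Laz10,Loo09}.
\item[(e)] For very general $Y$, the Mukai flop of the zero section is the only other hyperk\"ahler model of $J$. On it, $\Theta$ contracts onto a variety birational to a hyperk\"ahler manifold of K3$^{[4]}$ type; see \cite[Theorem 2]{Sac23} and \cite{AL17}.
\end{itemize}
The \emph{lattice} of a contraction $X\to\ov X$ is the primitive sublattice $L\subset\Lambda$ spanned over $\QQ$ by the contracted curves. It is negative definite.

\begin{lemma}\label{lem:BL}
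Suppose that two contractions of OG10 type have lattices of rank at most $7$, which correspond under an isometry of the second cohomology groups. Then their targets have the same germs.
\end{lemma}

\begin{proof}
This is the argument of \cite{BL21}. By (a), we may assume that the isometry is a parallel transport. Locally trivial deformations of $\ov X$ correspond to deformations of $X$ that keep $L$ algebraic, and their period map is surjective \cite[Theorems 1.1 and 1.3]{BL21}. So we can deform both contractions to the same very general period in $L^\perp$. By the Torelli theorem \cite{Mar11}, the two manifolds are then bimeromorphic, by a map respecting $L^\perp$. Now apply \cite[Theorem 1.2]{BL21}.
\end{proof}

\begin{lemma}\label{lem:A1}
Let $J^+$ be a hyperk\"ahler birational model of $J$, and let $\psi:J^+\to N$ be a contraction with lattice $\ZZ\Theta$. Then $\Theta$ is a smooth $\PP^1$-bundle over its image, outside finitely many fibres of $\psi$.
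\end{lemma}

\begin{proof}
We must show that, apart from finitely many points, $N$ has only transversal $A_1$ singularities. By Lemma \ref{lem:BL} we may take $Y$ very general. The general fibre of $\psi$ in $\Theta$ has class $\Theta\in\Lambda^\vee$, hence degree $1$ on $\eta$. So it is irreducible, and the general singularity has type $A_1$.

Let $\Sigma$ be the normalization of $\psi(\Theta)$. It has symplectic singularities. By (e) and \cite{GLR13}, a $\QQ$-factorial terminalization $\Sigma'$ of it is smooth of K3$^{[4]}$ type. Locally trivial deformations of $N$ induce locally trivial deformations of $\Sigma$. For a very general one, $H^2(N,\QQ)$ is an irreducible Hodge structure, and the symplectic form is nonzero on $\Sigma$. So the maps
$$ H^2(N,\QQ)\longrightarrow H^2(\Sigma,\QQ)\longrightarrow H^2(\Sigma',\QQ) $$
are injective. Both ends have dimension $23$. Hence $\Sigma=\Sigma'$, and a very general deformation of $N$ induces a very general deformation of $\Sigma$. The latter has no proper subvarieties of positive dimension \cite{Ver98}. Therefore all leaves of $N$ of dimension less than $8$ are points.
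\end{proof}

\begin{proposition}\label{prop:theta}
For every smooth cubic fourfold $Y$, the divisor $\Theta$ contains no symplectic leaf of $\ov J_Y$.
\end{proposition}

\begin{proof}
Suppose that it contains the leaf of a point $x$. Then $x$ is singular, so its fibre $F\subset J$ is connected of positive dimension. Both $\eta$ and $\Theta$ have degree $0$ on the curves in $F$.

Consider a wall $\beta^\perp$ through a class $\Theta+k\eta$ with $k\geq2$. Write $\beta=\beta'+\beta''$ with $\beta'\in U$ and $\beta''\perp U$. If $\beta'\neq0$ then $q(\beta')\leq-2$. If $\beta''\neq0$ then $q(\beta'')\leq-8/3$, by (d). So by (b) one of the two vanishes. The only walls with $\beta\in U$ are $(\Theta-\eta)^\perp$ at $k=3$ and $\Theta^\perp$ at $k=2$.

Take an ample class $\Theta+k\eta+\nu$ on $J$, with $k$ large and $\nu\perp U$ small, and let $k$ decrease. At $k=3$ we meet a flop $J\dashrightarrow J^+$. At $k=2$ we meet a contraction $\psi$ of $J^+$ as in Lemma \ref{lem:A1}. By (e) and Lemma \ref{lem:BL}, the flopping locus is contracted to a finite set. So it contains no curve of $F$.

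The class $\Theta+\frac52\eta$ is negative on the flopping curves and is nef on $J^+$. If a curve of $F$ met the flopping locus, its strict transform would have negative degree on this class, by the negativity lemma. Hence $F$ is disjoint from the flopping locus, and we can regard it as a subset of $J^+$. The map $\psi$ is finite on $F$.

Let $\theta$ be a local equation of $\Theta$ at $x$. It vanishes on the leaf of $x$, so its Hamiltonian flow fixes $x$ and preserves $F$. By Lemma \ref{lem:A1}, $\Theta$ is a smooth $\PP^1$-bundle at a general point of $F$. There the Hamiltonian vector field of $\theta$ is nonzero and is tangent to the fibres of $\psi$. So one of these fibres lies in $F$, a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:main}.}
The converse statement is contained in Proposition \ref{prop:intro}. Let $X\to\ov X$ be a small contraction with lattice $L$, and let $x\in\ov X$.

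Assume first that $\rk L\leq7$. An effective divisor with class in $L$ would be contracted. So by (b), $L_\QQ\cap\Lambda^\vee$ has no class of square $-2$ or $-2/3$. The lattice $L^\perp$ is even and indefinite of rank at least $17$, and its discriminant group has at most $8$ generators. Hence it contains a hyperbolic plane \cite[Corollary 1.13.5]{Nik79}. The complement of this plane in $\Lambda$ is isometric to the lattice $U^\perp$ in (c), which is unique in its genus.

By (d), a very general period orthogonal to $L$ comes from a smooth cubic fourfold $Y$, and the Picard lattice of $J$ is $U\oplus L$. Since $L$ is spanned by wall classes, it is the lattice of $J\to\ov J_Y$. These cubics have at least $13$ moduli. Cubics having a cone over the Fermat surface as a hyperplane section have $21-11=10$ moduli, so $Y$ is not one of them. By Lemma \ref{lem:BL}, $(\ov X,x)$ is a germ of $\ov J_Y$. By Proposition \ref{prop:theta} it is a germ of $\ov J_Y\setminus\Theta$, and Proposition \ref{prop:intro} applies.

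We now reduce the general case to this one. The walls coming from $L$ divide $N^1(X/\ov X)$ into finitely many cones. Each cone $\tau$ has an ample model $X_\tau\to\ov X$. It is a small contraction of a hyperk\"ahler model of $X$, whose lattice has rank equal to the codimension of $\tau$. Call a point $y\in X_\tau$ over $x$ \emph{tight} if the classes that are $\QQ$-Cartier at $y$ are exactly those in the span of $\tau$. In codimension $0$ every point over $x$ is tight.

There is no tight point in codimension $7$. Indeed, its local class group would have rank at least $7$. But by the first part of the proof it is a germ of some $Z_\lambda$, whose local class groups have rank at most $6$ by Proposition \ref{prop:res} (ii).

We claim that if $y\in X_\tau$ is tight and $X_\tau\to\ov X$ is not an isomorphism at $y$, then there is a tight point in the next codimension. Inside the span of $\tau$, pass from $\tau$ to $-\tau$ by crossing one facet at a time. Suppose that the contraction attached to a facet is not an isomorphism at $y$. Then the image of $y$ is tight for that facet, and we are done. Otherwise, the next model is isomorphic to the present one near $y$, and we carry $y$ along.

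If we reach $-\tau$ in this way, take a divisor $A$ in the relative interior of $\tau$. Over a neighbourhood of $x$, suitable multiples $kA$ and $-kA$ have sections which do not vanish at $y$. Their product is a unit at $x$. So $A$ is $\QQ$-Cartier at $x$, and $X_\tau\to\ov X$ is an isomorphism over $x$, contrary to our assumption. This proves the claim.

Starting in codimension $0$, the process must therefore stop at a cone $\tau$ of codimension at most $6$, with $(X_\tau,y)\cong(\ov X,x)$. The first part of the proof applies to $X_\tau$. \qed

\end{document}
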